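\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\xx}{{\bf x}}
\newcommand{\yy}{{\bf y}}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Quantum Hall effect in interacting graphene,\\ uniformly in the magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider electrons on the honeycomb lattice with a finite range interaction of strength $U$
and a small magnetic flux $B$ per hexagon. We prove that the gaps between the relativistic
Landau levels, which are of order $\sqrt B$, remain open for $|U|\le U_0$, with $U_0$
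independent of $B$, and that the Hall conductance in the $n$-th gap is exactly $(4n+2)e^2/h$.
To leading order the interaction only multiplies the gaps by the renormalization of the Fermi
velocity. The gap estimate also holds for non uniform fields. The proof is a Renormalization
Group analysis in two regimes, in which the gain obtained above the magnetic energy scale
compensates the small divisors below it.
\end{abstract}

\section{Model and results}

\subsection{Introduction}

The clearest signature of Dirac fermions in graphene is its quantum Hall effect. In a magnetic
field the conical bands split into Landau levels with energies proportional to
$\pm\sqrt{|n|B}$, and between consecutive levels the Hall conductance takes the anomalous values
$(4n+2)e^2/h$ \cite{GS,No,Zh}. For non interacting electrons on the honeycomb lattice this is a
theorem \cite{BH}. In experiments, however, the flux per hexagon is of order $10^{-3}$, and the
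Landau gaps are much smaller than the interaction between nearby electrons. The plateaus are
expected to survive because short range interactions are irrelevant for Dirac fermions, see
e.g.\ \cite{He}. The mathematical problem is therefore to establish the effect for an
interaction which stays {\it fixed} while $B\to0$.

To our knowledge this problem was open. The quantization theorems of \cite{HM,BBDF} hold at any
coupling, but they {\it assume} a many body gap. The universality theorem of \cite{GMP17} and
the gap stability theorems of \cite{Ha,DS} need no such assumption, but their range of couplings
shrinks to zero with the one body gap, hence with $B$. The closest results are those of
\cite{GM}, where the ground state at $B=0$ is constructed, and of \cite{GJMP,GMP20}, where the
interacting Haldane model is treated for couplings much larger than its gap. In these models
the net flux vanishes, and the analysis uses translation invariance with a unit cell of two
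sites. In a uniform field the magnetic cell contains at least of order $1/B$ sites, and the
vector potential is not a small perturbation in any gauge.

In this paper we solve the problem for finite range interactions. We show that, in any weak
magnetic field, the gaps of the hopping operator at energies of order $\sqrt B$ are inherited by
the many body Hamiltonian, multiplied by a factor $v(U)$ which does not depend on the field. The
quantization of the Hall conductance follows.

The key idea comes from Mastropietro's construction of an interacting Weyl semimetal \cite{M}.
There the scales are divided into two regimes, and the factors gained from the irrelevance of
the interaction in the first one compensate the inverse powers of a small velocity produced by
the second. Two regimes of this kind were later used for fermionic chains \cite{BM} and for
dimers near the frozen phase \cite{GMRT}. Here the small parameter is the Landau gap. In the
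first regime the field is a small perturbation {\it locally}, in a gauge adapted to each point,
and the effective interaction gains a power of $B$. In the second regime the field is treated
exactly, and this gain pays for the small gap.

Two further points are needed. Since momentum is not conserved, we absorb the whole self energy
into the propagator and cut it off by resolvents, which can be estimated in coordinate space.
Moreover, we stop the first regime at a length $\ell$ slightly {\it shorter} than the magnetic
length $B^{-1/2}$. A first order comparison with the zero field theory then gives an error
$B\ell\ll\sqrt B$ on the energies, which is enough to resolve the Landau levels.

We use the standard tree and determinant bounds of the fermionic Renormalization Group
\cite{Br,GK,Le,SW,PS}. The local gauges are those of gauge covariant magnetic perturbation
theory \cite{Ne}. The passage from imaginary time decay to a spectral gap follows an idea
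of \cite{DS}.

\subsection{The model}

Let $\Lambda$ be the honeycomb lattice with $L\times L$ cells and periodic boundary conditions.
We denote by $|x-y|$ the Euclidean distance on the torus, and by $\sigma$ the multiplication by
$\sigma_x=\pm1$ on the two sublattices. Given phases $\theta_{xy}=-\theta_{yx}$, the hopping
operator is
\[
K_\theta(x,y)=-e^{i\theta_{xy}}\quad\text{if $x,y$ are nearest neighbors},
\]
and zero otherwise. We say that $\theta$ has {\it strength at most $B$} if the sum of the
phases around each hexagon lies in $[-B,B]$ modulo $2\pi$. The field is {\it uniform} if all
these sums equal $B$, which requires $BL^2\in2\pi\mathbb Z$.

Let $a^\pm_x=(a^\pm_{x\uparrow},a^\pm_{x\downarrow})$ be fermionic operators and
$n_x=a^+_x\cdot a^-_x$. The Hamiltonian on Fock space is
\begin{equation}\label{H}
H=\sum_{x,y}a^+_x\,(K_\theta+u-\mu)(x,y)\,a^-_y+U\sum_{x,y}w(x,y)(n_x-1)(n_y-1).
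\end{equation}
The potential $w$ is real, of finite range, and invariant under the symmetries of the lattice.
The Hubbard model is $w(x,y)=\frac12\delta_{xy}$. The operator $u$ is any self-adjoint on site
operator, for instance a disordered potential plus a Zeeman term.

To define the Hall conductance, add phases $\varphi_1,\varphi_2$ to the bonds crossing two
fundamental cuts of the torus. If the ground state is simple for every $\varphi$, with
projection $P(\varphi)$, we set, in units $e=\hbar=1$,
\begin{equation}\label{hall}
\sigma_H=\int_{[0,2\pi]^2}\frac{d\varphi}{(2\pi)^2}\;
i\operatorname{Tr}P[\partial_1P,\partial_2P].
\end{equation}
This is the Kubo conductance averaged over $\varphi$, and $2\pi\sigma_H$ is the Chern number of
the ground state bundle \cite{AS,NTW}.

\subsection{The non interacting case}

At $\theta=0$ the Bloch matrix $\hat K_0(\vec k)$ anticommutes with $\sigma$ and vanishes at two
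Dirac points $\pm\vec p_F$. Its eigenvalues have modulus comparable to the distance of $\vec k$
from these points. For $k=(k_0,\vec k)$ we write
\[
|k|=|\operatorname{Re}k_0|+\dist(\operatorname{Re}\vec k,\{\pm\vec p_F\}).
\]
Then, for real $k$ and $m>0$,
\begin{equation}\label{free}
\big\|(ik_0+\hat K_0(\vec k)\pm m\sigma)^{-1}\big\|\le C(m+|k|)^{-1}.
\end{equation}

In a uniform field the Landau levels are $E_n=\sgn(n)(\sqrt3\,|n|B)^{1/2}$, $n\in\mathbb Z$. We
use the following known facts \cite{BH}, stated in our normalization. Fix $n$ and $\eta>0$, and
let
\[
I_{n,\eta}=[E_n+\eta\sqrt B,\;E_{n+1}-\eta\sqrt B].
\]
For $B$ small enough the hopping operator on the infinite lattice has no spectrum in
$I_{n,\eta}$. The projection on the spectrum below $I_{n,\eta}$ has trace $1+(2n+1)B/2\pi$ per
cell and per spin, and Chern number $2n+1$; this fixes the orientation in \eqref{hall}. The
operators on the torus, as $\varphi$ varies, are the Bloch fibers of the operator on the
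infinite lattice. Hence, for $U=0$, $u=0$ and $\mu\in I_{n,\eta}$, the number of particles and
the conductance are
\begin{equation}\label{values}
\mathcal N=2L^2+(4n+2)\frac{BL^2}{2\pi},\qquad \sigma_H=\frac{4n+2}{2\pi}.
\end{equation}

\subsection{Grassmann integral representation}

Let $\xx=(t,x,s)$ collect the imaginary time $t\in\mathbb R$, the site and the spin. When the
ground state $\Omega$ is simple, the Schwinger functions are the expectations in $\Omega$ of
time ordered products of the operators $a^\pm_\xx=e^{tH}a^\pm_{xs}e^{-tH}$. Suppose that
$\mu\notin\spec(K_\theta+u)$ and put
\[
D_0=\partial_t+K_\theta+u-\mu .
\]
At fixed $L$ the Schwinger functions are analytic near $U=0$. The Taylor series of the connected
ones are generated by
\begin{equation}\label{gen}
\mathcal W(\phi)=\log\int P_{D_0^{-1}}(d\psi)\,e^{V(\psi,\phi)},
\end{equation}
\[
V=-U\int dt\sum_{x,y}w(x,y)(\psi^+_{t,x}\cdot\psi^-_{t,x})(\psi^+_{t,y}\cdot\psi^-_{t,y})
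+(\phi^+,\psi^-)+(\psi^+,\phi^-).
\]
Here $P_g$ is the Gaussian Grassmann integration with propagator
$\langle\psi^-\psi^+\rangle=g$. At equal times $D_0^{-1}$ is the mean of its one sided limits,
which accounts for the subtraction in $n_x-1$. Terms independent of the fields are always
dropped.

We shall use three rules:
\begin{enumerate}
\item $P_{g+g'}$ is the convolution of $P_g$ and $P_{g'}$.
\item A factor $e^{-(\psi^+,\Pi\psi^-)}$ changes $g$ into $(1+g\Pi)^{-1}g$.
\item The substitution $\psi^+\to\psi^+S$ changes $g$ into $gS$.
\end{enumerate}
They are identities between formal series in $U$ and $\phi$, each order being a finite sum of
absolutely convergent Feynman integrals. With their help we rewrite \eqref{gen} as a convergent
expansion. In Section 3.2 we show that its sum gives the Schwinger functions of $H$.

\subsection{Main results}

Throughout the paper $\alpha=1/200$; this value is not optimized.

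\begin{theorem}\label{T1}
There are constants $U_0,B_0,c_0>0$ and a real analytic function $v(U)=1+O(U)$, all depending
only on $w$, with the following property. Let $0<B\le B_0$ and $L\ge L_0(B)$, and let $\theta$
have strength at most $B$. Assume that
\begin{equation}\label{hyp}
\begin{gathered}
|E|\le B^{\frac12-\alpha},\qquad B^{\frac12+\alpha}\le\delta<\Delta\le B^{\frac12-\alpha},\\
\dist(E,\spec K_\theta)\ge\Delta,\qquad \|u\|\le c_0\delta .
\end{gathered}
\end{equation}
Then for every $U\in[-U_0,U_0]$ the Hamiltonian \eqref{H} with $\mu=v(U)E$ has a simple ground
state, separated from the rest of the spectrum by a gap at least $v(U)(\Delta-\delta)$.
\end{theorem}

\begin{theorem}\label{T2}
Let $U_0,c_0,v$ be as above, and fix $n\in\mathbb Z$ and $\eta>0$. Consider a uniform field with
$0<B\le B_1(n,\eta)$ and $L\ge L_0(B)$. If
\[
|U|\le U_0,\qquad \mu\in v(U)I_{n,\eta},\qquad \|u\|\le c_0\eta\sqrt B/4,
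\]
then the ground state is simple, the gap is at least $v(U)\eta\sqrt B/4$, and $\mathcal N$ and
$\sigma_H$ are given exactly by \eqref{values}.
\end{theorem}

\noindent{\bf Remarks}
\begin{enumerate}
\item $U_0$ does not depend on $B$, $n$, $\eta$ or $L$. The ratio between the interaction and
the gap can thus be arbitrarily large.
\item The factor $v(U)$ is the ratio of the interacting to the free Fermi velocity at $B=0$, see
\eqref{vel}. The location of the plateaus is sharp. Indeed, take $u=0$ and apply Theorem
\ref{T2} to $n-1,n,n+1$ with $\eta$ small. The $n$-th plateau of $\mathcal N(\mu)$ must then have
endpoints $v(U)E_n+o(\sqrt B)$ and $v(U)E_{n+1}+o(\sqrt B)$.
\item The gap is uniform in $L$ and $\varphi$. By \cite{BBDF} the integrand of \eqref{hall} is
then constant up to $O(L^{-\infty})$, so the average over $\varphi$ can be dropped in the
thermodynamic limit.
\item We do not describe the windows of width $o(\sqrt B)$ around the levels, where the
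interaction can split the spin and valley degeneracy. Unscreened Coulomb forces, and disorder
strong enough to close the gap, are not covered.
\end{enumerate}

\section{Renormalization Group analysis: the first regime}

\subsection{Norms and local gauges}

The scales are
\[
\ell_j=\gamma^j,\qquad m_j=1/\ell_j,\qquad \nu_j=\kappa/\ell_j,\qquad j\ge0 .
\]
The parameters are fixed in this order: $\kappa$ small, $\gamma$ large, $A$ large, $\e$ small,
and then $U_0$, $c_0$, $B_0$. Constants $C$ may depend on $w,\kappa,\gamma$, but not on
$A,\e,j,B,L$.

All kernels are invariant under time translations. Let $d(\xx,\yy)$ be the sum of the distances
in time and in space. For an operator $T$ we set
\[
\|T\|_{p,\nu}=\max\Big\{\sup_\xx\|e^{\nu d(\xx,\cdot)}T(\xx,\cdot)\|_{L^p},\;
\sup_\yy\|e^{\nu d(\cdot,\yy)}T(\cdot,\yy)\|_{L^p}\Big\},
\]
and we call the two terms the row and the column norm. For $p=1$ kernels may be measures in
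time. Young's inequality for integral operators gives
\begin{equation}\label{young}
\|TT'\|_{q,\nu}\le\|T\|_{p,\nu}\|T'\|_{r,\nu},\qquad 1+\tfrac1q=\tfrac1p+\tfrac1r ,
\end{equation}
and $\|T\|_{1,0}$ bounds the operator norm on $L^2$. For a kernel with several arguments we set
\[
\|F\|_\nu=\max_i\sup_{\xx_i}\int\prod_{k\ne i}d\xx_k\,
e^{\nu\diam(\xx_1,\xx_2,\dots)}|F(\xx_1,\xx_2,\dots)| .
\]
If $W_{p,q}$ is the kernel of the monomials of a potential $W$ with $p$ fields $\psi$ and $q$
fields $\phi$, we write
\[
|W|_{h,h',\nu}=\sum_{p,q}h^p(h')^q\|W_{p,q}\|_\nu .
\]

Every kernel $F$ constructed below is covariant under time independent gauge transformations,
so these norms do not depend on the gauge. It has a counterpart $F^0$, obtained by setting
$\theta=0$ and $u=0$ with the same $L,U,\mu$. Bounds on $F$ are always meant to hold for $F^0$
too.

Let $L\ge1/B$. For each site $o$ we fix a gauge in which
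\begin{equation}\label{gauge}
|K_\theta(x,y)-K_0(x,y)|\le CB(1+|x-o|).
\end{equation}
An axial gauge gives this in a parallelogram of side $L/2$ centered at $o$. Outside it the bound
is trivial, because $BL\ge1$. Let $F^{(o)}$ denote $F$ in this gauge. At scale $j$ the expected
relative size of $F^{(o)}-F^0$ near $x$ is
\[
\rho_j(x,o)=\ell_j\big[B(\ell_j+|x-o|)+\|u\|\big],\qquad
\bar\rho_j=\rho_j(o,o)=B\ell_j^2+\|u\|\ell_j .
\]
We define the {\it starred norm} at scale $j$ by
\[
\|F\|^*_\nu=\sup_o\max_i\sup_{\xx_i}\frac1{\rho_j(x_i,o)}\int\prod_{k\ne i}d\xx_k\,
e^{\nu\diam(\xx_1,\xx_2,\dots)}|F^{(o)}-F^0| ,
\]
and $\|T\|^*_{p,\nu}$, $|W|^*_{h,h',\nu}$ in the same way. Note that
\begin{equation}\label{rho}
\rho_{j+1}\ge\gamma\rho_j,\qquad
\frac{\rho_j(y,o)}{\rho_j(x,o)}\le1+\frac{|x-y|}{\ell_j}\le\kappa^{-1}e^{\nu_j|x-y|}.
\end{equation}
Write the difference of two products by changing one factor at a time, and use \eqref{rho} to
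move the argument of $\rho_j$. This gives
\begin{equation}\label{leib}
\|TT'\|^*_{q,\nu-\nu_j}\le
C\big(\|T\|^*_{p,\nu}\|T'\|_{r,\nu}+\|T^0\|_{p,\nu}\|T'\|^*_{r,\nu}\big).
\end{equation}
The same holds for any bounded number of factors, with the same loss $\nu_j$ in the exponent.

\subsection{The multiscale integration}

For an operator $D$ define
\[
R_j^\pm[D]=(D\pm m_j\sigma)^{-1},\qquad G_j[D]=\tfrac12\big(R_j^+[D]+R_j^-[D]\big).
\]
The operator $G_j[D]$ is an inverse of $D$ with an infrared cutoff at length $\ell_j$. The
resolvent identity gives
\begin{equation}\label{chi}
R_j^+-R_j^-=-2m_jR_j^+\sigma R_j^-,\qquad
1-DG_j[D]=-m_j^2\,\sigma R_j^+\sigma R_j^- .
\end{equation}

We first integrate the on site propagator
\[
G_{-1}=\tfrac12\sum_\pm(\partial_t-\mu\pm1)^{-1},\qquad
G_{-1}(t)=\tfrac12\sgn(t)\,e^{\mu t-|t|},
\]
and put $W_0(\psi,\phi)=\log\int P_{G_{-1}}(d\xi)e^{V(\psi+\xi,\phi)}$. Assume inductively that
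\begin{equation}\label{ind}
\mathcal W(\phi)=\log\int P_{D_j^{-1}-G_{j-1}}(d\psi)\,e^{W_j(\psi,\phi)} .
\end{equation}
Set
\[
G_j=G_j[D_j],\qquad g_j=G_j-G_{j-1},\qquad \chi_j=1-D_jG_j .
\]
We integrate the field with propagator $g_j$ and separate the term with two fields $\psi$ and no
field $\phi$:
\begin{equation}\label{step}
\log\int P_{g_j}(d\xi)\,e^{W_j(\psi+\xi,\phi)}=-(\psi^+,\Pi_j\psi^-)+\widetilde W_j(\psi,\phi).
\end{equation}
The remaining propagator is $D_j^{-1}-G_j=D_j^{-1}\chi_j$. Absorbing $\Pi_j$ turns it into
$D_{j+1}^{-1}\chi_j$, where
\[
D_{j+1}=D_j+\Sigma_j,\qquad \Sigma_j=\chi_j\Pi_j .
\]
Since $1-D_{j+1}G_j=\chi_j(1-\Pi_jG_j)$, we have
\[
D_{j+1}^{-1}\chi_j=(D_{j+1}^{-1}-G_j)S_j,\qquad S_j=(1-\Pi_jG_j)^{-1}.
\]
Therefore \eqref{ind} holds at scale $j+1$ with
\begin{equation}\label{next}
W_{j+1}(\psi^+,\psi^-,\phi)=\widetilde W_j(\psi^+S_j,\psi^-,\phi).
\end{equation}
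The inverses $D_j^{-1}$ exist as formal series, because $\Sigma_i=O(U)$. They do not enter the
recursion for $W_j$ and $D_j$, and only the last one will have to be estimated.

\subsection{Tree expansion for the effective potentials}

We say that $g$ has {\it determinant bound} $b$ if
\[
\big|\det[\langle e_k,e'_l\rangle g(\xx_k,\yy_l)]_{k,l\le n}\big|\le b^{2n}
\]
for all $n$, all points, and all unit vectors $e_k,e'_l$ of a Hilbert space. By the
Gram--Hadamard inequality this holds if $g(\xx,\yy)=\langle f_\xx,f'_\yy\rangle$ with
$\|f_\xx\|,\|f'_\yy\|\le b$. In particular, suppose that $g=\sum_rT_rT'_r$, with the $L^2$ row
norm of $T_r$ at most $\tau_r$ and the $L^2$ column norm of $T_r'$ at most $\tau'_r$. Then we can
take
\begin{equation}\label{gram}
f_\xx=\bigoplus_r\sqrt{\tau'_r/\tau_r}\;\overline{T_r(\xx,\cdot)},\qquad
f'_\yy=\bigoplus_r\sqrt{\tau_r/\tau'_r}\;T'_r(\cdot,\yy),\qquad b^2=\sum_r\tau_r\tau'_r .
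\end{equation}

\begin{lemma}\label{Ltree}
There is $c_1>0$, depending only on $\kappa$, with the following property. Let $g$ have
determinant bound $b\le h/8$, and let
\[
\|g\|_{1,\nu}\le\mathfrak a,\qquad |W|_{h,h',\nu}\le\mathfrak w,\qquad
\mathfrak a\mathfrak wh^{-2}\le c_1 .
\]
Then the expansion of $W'=\log\int P_g(d\xi)e^{W(\psi+\xi,\phi)}$ in powers of $W$ converges, and
\begin{equation}\label{tree1}
|W'|_{h/2,h',\nu}\le2\mathfrak w .
\end{equation}
This remains true if $d$ is replaced by the distance in time alone.

Suppose moreover that $g$ and $g^0$ have Gram vectors of norm at most $b$, that in the gauge of
$o$ the vectors attached to a point $\xx$ differ by at most $Cb\rho_j(x,o)$, and that
$\|g\|^*_{1,\nu}\le C\mathfrak a$. Then
\begin{equation}\label{tree2}
|W'|^*_{h/2,h',\nu-\nu_j}\le2|W|^*_{h,h',\nu}+C\mathfrak w .
\end{equation}
\end{lemma}

\begin{proof}
The term of order $n$ is $1/n!$ times a truncated expectation of $n$ copies of $W$. By the
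Brydges--Battle--Federbush formula \cite{Br,Le,SW}, a truncated expectation of monomials is a
signed sum over the trees connecting them. Each line of the tree carries a propagator. The other
fields $\xi$ form a determinant of the type above, averaged with a probability measure which
does not depend on $g$.

Consider a monomial with $p$ fields $\psi$, at a vertex of degree $r$. The fields on the tree
lines can be chosen in at most $p!/(p-r)!$ ways. Each other field is either external, with weight
$h/2$, or in the determinant, with weight $b$. Even with $2b$ in place of $b$ we have
\[
\frac{p!}{(p-r)!}\Big(\frac h2+2b\Big)^{p-r}\le r!\Big(\frac4h\Big)^rh^p .
\]
The diameter of the external points is at most the sum of the diameters of the monomials and of
the lengths of the lines. We root the tree at the fixed external point and integrate from the
leaves; each line gives a factor $\mathfrak a$. By Cayley's formula the sum of $\prod_ir_i!$ over
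the trees is at most $n!$ times an exponential in $n$. The term of order $n$ is thus bounded by
$\mathfrak w(C_0\mathfrak a\mathfrak wh^{-2})^{n-1}$, with $C_0$ an absolute constant. This
proves \eqref{tree1}.

For \eqref{tree2} we subtract the two expansions and change one factor at a time. A factor is a
kernel of $W$, a tree line, or one Gram vector in a determinant. The changed factor carries
$\rho_j(x,o)$, where $x$ is its point on the side of the root, or the point of the Gram vector.
By \eqref{rho} we replace $x$ by the root, at the cost of a factor $\kappa^{-1}$ and of $\nu_j$ in
the exponent. For $n=1$ with the kernel changed, $x$ is already the root, and the contribution is
at most $|W|^*$. For $n\ge2$ the changed kernels contribute at most
$\kappa^{-1}\sum_{n\ge2}n(C_0c_1)^{n-1}|W|^*\le|W|^*$. There are $n-1$ choices of a line, and the
number of choices of a Gram vector is absorbed by replacing $b$ with $2b$. These terms sum to
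$C\mathfrak w$.
\end{proof}

The weights of the fields and the size of the effective potential at scale $j$ are
\[
h_j=A\ell_j^{-2/3},\qquad h'_j=\e^2h_j\ell_j^{-2},\qquad
N_j=\ell_jh_j^{-2}|W_j|_{h_j,h_j',10\nu_j},
\]
and $N_j^*$ is defined with the starred norm. We call the parameters {\it admissible at scale
$j$} if $U,\mu\in\mathbb C$ and
\begin{equation}\label{adm}
|U|<2U_0,\qquad|\mu|<\nu_j,\qquad\bar\rho_j\le\e,\qquad L\ge\max(\ell_j,1/B).
\end{equation}
For the zero field quantities the conditions involving $B$ and $u$ are omitted. The aim of this
section is the following result.

\begin{lemma}\label{Lflow}
For parameters admissible at scale $j$, the kernels of $W_j$ and of $\Sigma_i$, $i<j$, are
analytic in $(U,\mu)$, and
\begin{gather}
N_j\le\e\,\ell_j^{-1/4},\qquad N_j^*\le\e^{3/4}\ell_j^{-1/4},\label{I1}\\
\|\Sigma_i\|_{1,\nu_i}\le\e^{1/2}\ell_i^{-5/4},\qquad
\|\Sigma_i\|^*_{1,\nu_i}\le\e^{1/2}\ell_i^{-5/4}.\label{I2}
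\end{gather}
The starred norm of $\Sigma_i$ is taken at scale $i$.
\end{lemma}

The proof is by induction on $j$. In Section 2.4 we assume the statement at scale $j$ and bound
the propagators. In Section 2.5 we close the induction.

\subsection{Symmetries and bounds on the propagators}

Take first $\theta=0$, $u=0$, $\mu=0$. We lift $\Sigma_i$ to the infinite lattice by assigning
each entry to the shortest displacement which represents it, with equal shares in case of ties.
This preserves the norm and the lattice symmetries, and periodization gives back $\Sigma_i$.

The recursion preserves spin rotations and lattice symmetries. Those which exchange the
sublattices exchange $R^+$ and $R^-$, and so leave $G_j$ invariant. It also preserves the chiral
symmetry
\[
\psi^\pm_{t,x}\to\mp\sigma_x\psi^\pm_{-t,x}
\]
of the potentials at $\phi=0$. Indeed, let $(\Theta T)(t;x,y)=\sigma_xT(-t;x,y)\sigma_y$. The
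operators $D_0$ and $G_{-1}$ are odd under $\Theta$. If $D_j$ is odd, then
$\Theta R_j^\pm=-R_j^\mp$. Hence $G_j$, $\Pi_j$ and $\Sigma_j$ are odd, while $\chi_j$ and $S_j$
are even.

The stabilizer of $\vec p_F$ in the point group is the dihedral group of order six, and it acts
irreducibly on the two dimensional Bloch space. By Schur's lemma $\hat\Sigma_i(k_0,\vec p_F)$ is
a scalar. By the chiral symmetry it vanishes at $k_0=0$. The vector representation occurs once
in the space of $2\times2$ matrices, so the gradient in $\vec k$ at $(0,\vec p_F)$ is
proportional to $\nabla\hat K_0(\vec p_F)$. The inversion relates the two Dirac points. Thus, as
in \cite{GM}, there are numbers $z_i,y_i$ such that
\[
\hat\Sigma_i(k)-iz_ik_0-y_i\hat K_0(\vec k)
\]
vanishes with its first derivatives at $(0,\pm\vec p_F)$. For real $U$ the kernels are real in
coordinate space, so $z_i,y_i$ are real.

Let $\mathcal S_n$ be the strip $|\operatorname{Im}k_0|,|\operatorname{Im}\vec k|\le20\nu_n$, and
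put $q_n=m_n+|k|$. We take $\gamma\ge40$. By \eqref{I2}, the derivatives of $\hat\Sigma_i$ of
order $r\le2$ are bounded by $C\e^{1/2}\ell_i^{r-5/4}$ on $\mathcal S_n$ for $n>i$. Therefore, on
this strip,
\begin{equation}\label{taylor}
\begin{gathered}
|z_i|+|y_i|\le C\e^{1/2}\ell_i^{-1/4},\qquad
\|\hat\Sigma_i(k)\|\le C\e^{1/2}\ell_i^{-1/4}q_n,\\
\|\hat\Sigma_i(k)-iz_ik_0-y_i\hat K_0(\vec k)\|\le
C\e^{1/2}\ell_i^{-5/4}\min(\ell_iq_n,\ell_i^2q_n^2).
\end{gathered}
\end{equation}

\begin{lemma}\label{Lres}
Assume Lemma \ref{Lflow} at scale $j$. For admissible parameters, each of the operators
$R=R^\pm_j[D_j]$ and, if $j\ge1$, $R=R_j^\pm[D_{j-1}]$ exists and satisfies
\begin{equation}\label{res}
\|R\|_{p,8\nu_j}+\|R\|^*_{p,8\nu_j}\le
\begin{cases}C\ell_j&p=1,\\ C\ell_j^{1/4}&p=4/3,\\ C&p=2.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
We treat $D_j$. The case of $D_{j-1}$ is obtained by replacing $\Sigma_{j-1}$ with zero.

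{\it (a) Zero field, $\mu=0$.} We work on the infinite lattice. For $n\le j$ and
$k\in\mathcal S_n$, the imaginary part of $k$ changes the free symbol by at most an absolute
constant times $\kappa m_n$. The self energies change it by at most $C\e^{1/2}q_n$, by
\eqref{taylor}. So \eqref{free} gives, for $\kappa$ and then $\e$ small,
\begin{equation}\label{symb}
\|\hat R^\pm_n[D_n](k)\|\le Cq_n^{-1}\qquad\text{on }\mathcal S_n .
\end{equation}
We write
\begin{equation}\label{tele}
R_j^\pm[D_j]=\sum_{n=0}^jT_n,\qquad T_0=R_0^\pm[D_0],\qquad
T_n=R_n^\pm[D_n]-R^\pm_{n-1}[D_{n-1}].
\end{equation}
Since $\|\hat\Sigma_{n-1}\|\le m_{n-1}$, the resolvent identity gives
$\|\hat T_n\|\le Cm_nq_n^{-2}$ on $\mathcal S_n$ for $n\ge1$. For $n=0$ we use \eqref{symb}.
Plancherel's theorem on finitely many shifted contours, followed by H\"older's inequality in
three dimensions, yields
\begin{equation}\label{planch}
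\|T_n\|_{2,15\nu_n}\le C\ell_n^{-1/2},\qquad
\|T_n\|_{p,12\nu_n}\le C\ell_n^{3/p-2}\quad(1\le p\le2).
\end{equation}
We sum over $n$ and periodize, using $L\ge\ell_j$. This gives the unstarred bounds \eqref{res}
with exponent $11\nu_j$.

{\it (b) Zero field, $\mu\neq0$.} For imaginary $\mu$ the recursion is conjugate to the one at
$\mu=0$ by the phase $e^{\mu t}$, which leaves the interaction invariant. Hence
\begin{equation}\label{ward}
\Sigma_i(t;x,y)\big|_\mu=e^{\mu t}\,\Sigma_i(t;x,y)\big|_{\mu=0}.
\end{equation}
By analyticity this Ward identity holds for $|\mu|<\nu_j$. The resolvent is then also multiplied
by $e^{\mu t}$, and the bounds on $R^0$ hold with exponent $10\nu_j$.

{\it (c) Non zero field.} Since $\rho_i/\ell_i\le\rho_j/\ell_j$ for $i\le j$, the bounds
\eqref{gauge} and \eqref{I2} give
\begin{equation}\label{Dstar}
\|D_j\|^*_{1,10\nu_j}\le C/\ell_j .
\end{equation}
Let $\tilde R$ be the operator whose column $\yy$, written in the gauge of the site $y$, is
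$R^0(\cdot,\yy)$. Then $(D_j\pm m_j\sigma)\tilde R=1+Y$, and in the same gauge
\[
Y(\cdot,\yy)=(D_j^{(y)}-D_j^0)R^0(\cdot,\yy).
\]
By \eqref{Dstar} and \eqref{rho}, the $L^1$ column norm of $Y$ with exponent $9\nu_j$ is at most
$C\bar\rho_j\le C\e$. Thus $R=\tilde R(1+Y)^{-1}$ is a right inverse with the required column
norms, and
\begin{equation}\label{param}
\text{the $L^1$ column norm of $R-\tilde R$, with exponent $9\nu_j$, is at most }
C\bar\rho_j\ell_j .
\end{equation}
The transposed construction gives a left inverse, with the same statements for rows. The two
inverses coincide, since at each frequency the operators are finite matrices. Finally, in any
gauge $R-R^0=-R(D_j-D_j^0)R^0$, so the starred bounds follow from \eqref{Dstar}, \eqref{young}
and \eqref{rho}.
\end{proof}

\begin{lemma}\label{Lslice}
Under the same assumptions, $g_j$ satisfies the hypotheses on $g$ in both parts of Lemma
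\ref{Ltree}, with
\[
\nu=7\nu_j,\qquad \mathfrak a=C\ell_j,\qquad b^2=C\ell_j^{-3/2}.
\]
\end{lemma}

\begin{proof}
For $j\ge1$ we write
\[
g_j=\big(G_j[D_{j-1}]-G_{j-1}[D_{j-1}]\big)+\big(G_j[D_j]-G_j[D_{j-1}]\big).
\]
The first difference is
\[
\tfrac12(m_{j-1}-m_j)\big(R_j^+\sigma R_{j-1}^+-R_j^-\sigma R_{j-1}^-\big),
\]
with all resolvents taken at $D_{j-1}$. By \eqref{chi} it is a sum of two terms of the form
$O(m_j^2)R\sigma R\sigma R$. The second difference is
$-\frac12\sum_\pm R_j^\pm[D_j]\chi_{j-1}\Pi_{j-1}R^\pm_j[D_{j-1}]$. By \eqref{chi} its terms have
the same form, with an extra factor $\Pi_{j-1}R$ on the right. The plain and starred $L^1$ norms
of this factor are at most $C$, by the bound \eqref{Pi} from the previous step of the induction.

By \eqref{young} and \eqref{res}, each term has $L^1$ norm at most $Cm_j^2\ell_j^3=C\ell_j$.
Moreover
\begin{equation}\label{RR}
\|R\|_{2,8\nu_j}\le C,\qquad
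\|R\sigma R\|_{2,8\nu_j}\le\|R\|_{4/3,8\nu_j}\|R\|_{4/3,8\nu_j}\le C\ell_j^{1/2}.
\end{equation}
Splitting each term after its first resolvent, \eqref{gram} gives $b^2=Cm_j^2\ell_j^{1/2}$. By
\eqref{leib} the starred norms of the factors obey the same bounds. This gives the conditions on
$\|g_j\|^*$ and on the differences of the Gram vectors. For $j=0$ we apply the same argument to
\[
g_0=-\tfrac12\sum_\pm R_0^\pm[D_0]\,(K_\theta+u\pm\sigma\mp1)(\partial_t-\mu\pm1)^{-1}.
\qedhere
\]
\end{proof}

\subsection{The flow of the effective parameters}

\begin{proof}[Proof of Lemma \ref{Lflow}]
We start at $j=0$. Pedra and Salmhofer \cite{PS} proved that, for vectors $f_k,f_l'$ in a Hilbert
space and real numbers $t_k,t'_l$,
\[
\big|\det[\langle f_k,f'_l\rangle1_{t_k>t'_l}]\big|\le\prod_k\|f_k\|\|f'_k\| .
\]
The kernels $e^{-(1\pm\mu)|t|}$ have integrable Fourier transforms, and so have Gram
representations with bounded vectors. Hence $G_{-1}$ is a sum of two kernels of the type above,
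and by the Laplace expansion it has determinant bound $C$. The first part of Lemma \ref{Ltree},
with $h=2h_0$, gives $N_0\le C(A^2|U|+\e^2)\le\e$. The potential $W_0$ does not depend on
$\theta$ or $u$, and it is gauge invariant. Thus $N_0^*=0$.

Assume the statement at scale $j$. For $A$ large the constant of Lemma \ref{Lslice} satisfies
$b\le h_j/8$. Also $\mathfrak a\mathfrak wh_j^{-2}\le C\e$. So Lemma \ref{Ltree} applies to
\eqref{step}. For the quadratic term it gives
\begin{equation}\label{Pi}
\|\Pi_j\|_{1,6\nu_j}\le C\e\,\ell_j^{-5/4},\qquad
\|\Pi_j\|^*_{1,6\nu_j}\le C\e^{3/4}\ell_j^{-5/4}.
\end{equation}
By \eqref{chi} and \eqref{res}, the plain and starred $L^1$ norms of $\chi_j$ are at most $C$.
This proves \eqref{I2} for $i=j$. Similarly
\[
\|S_j-1\|_{1,6\nu_j}\le C\e,\qquad \|S_j\|^*_{1,4\nu_j}\le C\e^{3/4}.
\]

The substitution \eqref{next} therefore costs at most a factor $2$ per field. This is still true
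when the factor $1+|x-y|/\ell_j$ of \eqref{rho} is inserted in the kernel of $S_j$. In the starred
norm, a further factor $2$ per field absorbs the choice of the leg on which $S_j$ is changed.
Thus, with starred norms at scale $j$,
\begin{align*}
\ell_jh_j^{-2}|W_{j+1}|_{h_j/8,h_j',\nu_j}&\le2\e\,\ell_j^{-1/4},\\
\ell_jh_j^{-2}|W_{j+1}|^*_{h_j/8,h_j',\nu_j}&\le(2\e^{3/4}+C\e)\,\ell_j^{-1/4}.
\end{align*}

We now pass to the norms of scale $j+1$. We have $10\nu_{j+1}\le\nu_j$, and the weight of a
monomial with $p$ fields $\psi$ and $q$ fields $\phi$ is multiplied by
\[
\gamma^{7/3}\,(8\gamma^{-2/3})^p\,\gamma^{-8q/3}.
\]
In $W_{j+1}$ either $p\ge4$, or $q\ge1$ and $p+q\ge2$. In both cases this factor is at most
$8^4\gamma^{-1/3}\le\frac13\gamma^{-1/4}$, for $\gamma$ large. This is the irrelevance of the
interaction. Since $\rho_{j+1}\ge\rho_j$ and $C\e\le\e^{3/4}$, we obtain \eqref{I1} at scale
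$j+1$. All the series converge uniformly, so analyticity is preserved.
\end{proof}

The numbers $z_i,y_i$ are defined at zero field and $\mu=0$, so they depend only on $U$ and $L$.
They are analytic in $|U|<2U_0$ and bounded by \eqref{taylor}. At fixed $i$ their Taylor
coefficients are finite sums of Feynman integrals with exponentially decaying propagators, and so
converge as $L\to\infty$. By Vitali's theorem $z_i,y_i$ converge uniformly on $|U|\le U_0$ to
analytic functions $z_i^\infty,y_i^\infty$. We define
\begin{equation}\label{vel}
Z_j=1+\sum_{i<j}z_i,\qquad v_j=\frac{1+\sum_{i<j}y_i}{Z_j},\qquad
v(U)=\frac{1+\sum_{i\ge0}y_i^\infty}{1+\sum_{i\ge0}z_i^\infty}.
\end{equation}
These quantities are $1+O(\e^{1/2})$, they are real for real $U$, and $v(0)=1$. For $L$ large
enough, depending only on $j$,
\begin{equation}\label{vconv}
|v_j-v(U)|\le\ell_j^{-1/4}.
\end{equation}

\section{Renormalization Group integration: the second regime}

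We now assume \eqref{hyp} and take $U\in[-U_0,U_0]$, $v=v(U)$ and $\mu=vE$. Let $J$ be the largest
integer with $\ell_J\le B^{-1/2+2\alpha}$, and write
\[
\ell=\ell_J,\qquad m=m_J,\qquad R^\pm=R_J^\pm[D_J],\qquad Q=\frac1{\delta\ell}.
\]
The number $Q$ measures the small divisors of the second regime. By \eqref{hyp},
\[
B^{-\alpha}\le Q\le\gamma B^{-3\alpha},\qquad \ell\ge\gamma^{-1}B^{-0.49}.
\]
Hence each of the quantities
\begin{equation}\label{small}
(|\mu|+\Delta)\ell,\qquad QB\ell^2,\qquad Q\ell^{-1/16},\qquad Q^{5/2}\ell^{-1/4},\qquad
\ell^{-1/4}(|E|+\Delta)/\delta
\end{equation}
is at most $CB^\alpha$. In particular the parameters are admissible at scale $J$ for $B$ small.
We choose $L_0(B)\ge1/B$ so that \eqref{vconv} holds at $j=J$.

\subsection{The propagator below the magnetic scale}

We compare $D_J$ with the renormalized free operator in the same magnetic field,
\[
X=Z_J(\partial_t-\mu+v_JK_\theta).
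\]

\begin{lemma}\label{Lcomp}
$\|R^+-R_J^+[X]\|_{1,\nu_J}\le C\ell\,\big(\ell^{-1/16}+B\ell^2+\|u\|\ell\big)$.
\end{lemma}

\begin{proof}
Take first zero field and $\mu=0$, on the infinite lattice. For $n\le J$ and $k\in\mathcal S_n$,
\eqref{taylor} gives
\[
\|\hat D_n-\hat X\|\le C\sum_{i<n}\ell_i^{-5/4}\min(\ell_iq_n,\ell_i^2q_n^2)
+C\sum_{i\ge n}\ell_i^{-1/4}q_n\le Cq_n^{5/4}.
\]
The resolvents of $X$ satisfy \eqref{symb}, so
$\|\hat R_n^+[D_n]-\hat R^+_n[X]\|\le Cq_n^{-3/4}$. Let $T_n'$ be the terms of \eqref{tele} with
every $D_n$ replaced by $X$. For $n\ge1$ we have, on $\mathcal S_n$,
\[
\|\hat T_n-\hat T_n'\|\le C\min\big(m_nq_n^{-2},\,q_n^{-3/4}\big)\le Cm_n^{3/4}q_n^{-27/16}.
\]
The right side has $L^2$ norm at most $C\ell_n^{-9/16}$. As in \eqref{planch} we get
\[
\|T_n-T_n'\|_{1,12\nu_n}\le C\ell_n^{3/2-9/16}=C\ell_n^{15/16},
\]
and for $n=0$ this bound is trivial. We sum over $n$, periodize, and restore $\mu$ by
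\eqref{ward}. So the two zero field resolvents differ by at most $C\ell^{15/16}$ in the norm
$\|\cdot\|_{1,10\nu_J}$.

The operator $X$ satisfies \eqref{Dstar}, so part (c) of the proof of Lemma \ref{Lres} applies to
it as well. The parametrices $\tilde R$ of $D_J$ and of $X$ are the two zero field resolvents,
multiplied by the same phases. They therefore differ by at most $C\ell^{15/16}$. The claim
follows from \eqref{param} and its version for rows.
\end{proof}

\begin{lemma}\label{Llast}
For $c_0$ and $B_0$ small, $D_J$ is invertible. The propagator $g=D_J^{-1}-G_{J-1}$ has a
determinant bound $b$ with $b^2=CQ\ell^{-3/2}$. Its $L^1$ row and column norms with the weight
$e^{v(\Delta-\delta)|t|}$ are at most $CQ^{5/2}\ell$.
\end{lemma}

\begin{proof}
Since $D_JR^+=1-m\sigma R^+$, we have to construct
\[
M=(1-m\sigma R^+)^{-1},\qquad D_J^{-1}=R^+M .
\]
Let $\lambda$ be real, with $|\lambda|\le\lambda_0=v(\Delta-\delta/2)$. Conjugation by
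$e^{\lambda t}$ replaces $\mu$ with $\mu+\lambda$ in $X$. For any eigenvalue $e$ of $K_\theta$,
\eqref{vconv} and \eqref{small} give
\[
|v_Je-\mu-\lambda|\ge v\delta/2-|v-v_J|(\Delta+|E|)\ge\delta/4 .
\]
The conjugate of $X$ is a normal operator, so its inverse has norm at most $C/\delta$ on $L^2$.
By the identity
\[
(1-m\sigma R_J^+[X])^{-1}=1+m\sigma X^{-1},
\]
the conjugate of $1-m\sigma R_J^+[X]$ has an inverse of norm at most $CQ$.

We perturb this operator twice. First we replace $R^+_J[X]$ by $R^+$. Since
$\lambda_0\le\nu_J/4$, Lemma \ref{Lcomp} and \eqref{small} bound the change in operator norm by
$C(B^\alpha+c_0)/Q$. Then, as in the Combes--Thomas argument, we conjugate by
$e^{\pm c_0\delta|x-y|}$ for a fixed site $y$. By \eqref{res} the change is at most
$Cc_0\delta\ell=Cc_0/Q$. For $c_0$ and $B_0$ small a Neumann series shows that the inverse still
exists, with norm at most $CQ$.

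As this holds for all $|\lambda|\le\lambda_0$, the matrix $\hat M(k_0)$ is analytic in the strip
$|\operatorname{Im}k_0|\le\lambda_0$, and the inverses just constructed are the conjugates of
$M$. Given $\yy=(t',y,s')$, put $\omega(\xx)=e^{\lambda_0|t-t'|+c_0\delta|x-y|}$. Using
$\lambda=\pm\lambda_0$ we find
\begin{equation}\label{M}
\|Mf\|_2\le CQ\|f\|_2,\qquad\|\omega Mf\|_2\le CQ\|\omega f\|_2 ,
\end{equation}
and the same bounds for the transpose of $M$.

Now $g=g_J+D_J^{-1}\chi_J$, and $g_J$ is controlled by Lemma \ref{Lslice}. Since $M$ commutes
with $\sigma R^+$, \eqref{chi} gives
\begin{equation}\label{last}
D_J^{-1}\chi_J=-m^2R^+\,\big(M\sigma R^+\sigma R^-\big)
=-m^2\big(R^+\sigma R^+M\big)\,\sigma R^- .
\end{equation}
By \eqref{RR} and \eqref{M}, the columns of the first bracket have $L^2$ norm at most
$CQ\ell^{1/2}$, even with the weight $\omega$. The rows of $R^+$ have $L^2$ norm at most $C$. So
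\eqref{gram} gives the determinant bound.

By the Cauchy--Schwarz inequality, the same columns have $L^1$ norm at most
$C\delta^{-3/2}Q\ell^{1/2}=CQ^{5/2}\ell^2$ with the weight $e^{v(\Delta-\delta)|t-t'|}$.
Multiplying by $m^2\|R^+\|_{1,\nu_J}\le C/\ell$ we obtain the bound on the columns of $g$. The
second form in \eqref{last} gives the bound on the rows.
\end{proof}

\subsection{Convergence and spectral gap}

\begin{proof}[Proof of Theorem \ref{T1}]
We perform the integral \eqref{ind} at $j=J$ in one step. We use the first part of Lemma
\ref{Ltree}, with $h=h_J$, with the distance in time, and with $\nu=v(\Delta-\delta)$. By Lemmas
\ref{Lflow} and \ref{Llast},
\[
\frac{b^2}{h_J^2}\le CQ\ell^{-1/6},\qquad
\frac{\mathfrak a\mathfrak w}{h_J^2}\le CQ^{5/2}\,\e\,\ell^{-1/4}.
\]
Both quantities are small by \eqref{small}. Here the gain $\ell^{-1/4}$ from the first regime
compensates the divisors $Q$, with no further condition on $U$.

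We obtain kernels $\mathcal W_q$ with finite $L^1$ norm for the weight
$e^{\nu\max_{k,l}|t_k-t_l|}$. Their integrals against bounded functions of compact support are
real analytic in $U\in[-U_0,U_0]$. Indeed, the first regime is analytic in $(U,\mu)$, and by a
Neumann series the bounds on $M$ persist in a complex neighborhood of each real $U$. By the
identities of Section 2.2, their Taylor series at $U=0$ is that of the connected Schwinger
functions of $H$ along the curve $\mu=v(U)E$.

At $U=0$ the ground state is simple, since $\|u\|<\Delta$. Let $\mathcal I$ be the largest
interval in $[-U_0,U_0]$ which contains $0$ and on which the ground state $\Omega$ is simple. The
Fock space has finite dimension, so $\mathcal I$ is relatively open and the Schwinger functions
are real analytic on it. Hence on $\mathcal I$ the connected ones are given by the kernels
$\mathcal W_q$.

Let $U\in\mathcal I$, let $\mathcal E_0$ be the ground state energy, and let $\Psi\perp\Omega$ be
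a normalized eigenvector with energy $\mathcal E$. The fermionic operators act irreducibly, so
there is a monomial with $\langle\Psi,a_1\cdots a_r\Omega\rangle\ne0$, where each $a_k$ is some
$a^\pm_{xs}$. Replace $a_k$ by the average of $e^{tH}a_ke^{-tH}$ over a short interval of
negative times, with the intervals disjoint and chronologically ordered. If they are close enough
to $0$, the resulting operator $O$ still satisfies $\langle\Psi,O\Omega\rangle\ne0$. For $t>0$,
\[
|\langle\Psi,O\Omega\rangle|^2e^{-t(\mathcal E-\mathcal E_0)}\le
\langle O\Omega,e^{-t(H-\mathcal E_0)}O\Omega\rangle-|\langle\Omega,O\Omega\rangle|^2 .
\]
The right side is a finite sum of products of smeared connected Schwinger functions. In each
product at least one factor has two arguments at time distance at least $t$. So the right side
is $O(e^{-\nu t})$ as $t\to\infty$, and $\mathcal E-\mathcal E_0\ge\nu$.

The gap is therefore at least $v(U)(\Delta-\delta)$ on $\mathcal I$. By continuity of the
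eigenvalues $\mathcal I$ is closed, and so $\mathcal I=[-U_0,U_0]$.
\end{proof}

\subsection{The Hall conductance}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $E=\mu/v(U)\in I_{n,\eta}$, and put $\Delta=\eta\sqrt B/2$ and $\delta=\eta\sqrt B/4$. The
phases $\varphi$ do not change the flux through any hexagon. By Section 1.3, applied with
$\eta/2$, the conditions \eqref{hyp} hold for every $\varphi$ when $B\le B_1(n,\eta)$.

For $\tau\in[0,1]$ consider the Hamiltonian with coupling $\tau U$, on site term $\tau u$ and
chemical potential $v(\tau U)E$. By Theorem \ref{T1} it has a simple ground state for all $\tau$
and $\varphi$, with the stated gap at $\tau=1$. Its ground state projection is thus continuous in
$(\tau,\varphi)$. The number of particles and the Chern number are integers, so they do not
depend on $\tau$. At $\tau=0$ they are given by \eqref{values}.
\end{proof}

\begin{thebibliography}{99}
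\small
\bibitem{AS} J.~E. Avron, R. Seiler, Phys. Rev. Lett. 54, 259 (1985).
\bibitem{BBDF} S. Bachmann, A. Bols, W. De Roeck, M. Fraas, {\it Quantization of conductance in
gapped interacting systems}, Ann. Henri Poincar\'e 19, 695 (2018).
\bibitem{BH} S. Becker, R. Han, {\it Density of states and delocalization for discrete magnetic
random Schr\"odinger operators}, Int. Math. Res. Not. (2022). See also S. Becker, R. Han,
S. Jitomirskaya, M. Zworski, {\it Honeycomb structures in magnetic fields}, J. Phys. A 54 (2021).
\bibitem{BM} F. Bonetto, V. Mastropietro, {\it Quantum phase transition in an interacting
fermionic chain}, Ann. Henri Poincar\'e 17, 459 (2016).
\bibitem{Br} D.~C. Brydges, {\it A short course on cluster expansions}, Les Houches 1984,
North-Holland (1986).
\bibitem{DS} W. De Roeck, M. Salmhofer, {\it Persistence of exponential decay and spectral gaps
for interacting fermions}, Commun. Math. Phys. 365, 773 (2019).
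\bibitem{GK} K. Gawedzki, A. Kupiainen, {\it Gross--Neveu model through convergent perturbation
expansions}, Commun. Math. Phys. 102, 1 (1985).
\bibitem{GJMP} A. Giuliani, I. Jauslin, V. Mastropietro, M. Porta, {\it Topological phase
transitions and universality in the Haldane--Hubbard model}, Phys. Rev. B 94, 205139 (2016).
\bibitem{GM} A. Giuliani, V. Mastropietro, {\it The two-dimensional Hubbard model on the
honeycomb lattice}, Commun. Math. Phys. 293, 301 (2010).
\bibitem{GMP17} A. Giuliani, V. Mastropietro, M. Porta, {\it Universality of the Hall
conductivity in interacting electron systems}, Commun. Math. Phys. 349, 1107 (2017).
\bibitem{GMP20} A. Giuliani, V. Mastropietro, M. Porta, {\it Quantization of the interacting Hall
conductivity in the critical regime}, J. Stat. Phys. 180, 332 (2020).
\bibitem{GMRT} A. Giuliani, V. Mastropietro, B. Renzi, F. Toninelli, {\it Rough-to-frozen
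transition in non-integrable dimer models}, arXiv:2611.05516.
\bibitem{GS} V.~P. Gusynin, S.~G. Sharapov, Phys. Rev. Lett. 95, 146801 (2005).
\bibitem{Ha} M.~B. Hastings, {\it The stability of free Fermi Hamiltonians}, J. Math. Phys. 60,
042201 (2019).
\bibitem{HM} M.~B. Hastings, S. Michalakis, {\it Quantization of Hall conductance for interacting
electrons on a torus}, Commun. Math. Phys. 334, 433 (2015).
\bibitem{He} I.~F. Herbut, {\it Theory of integer quantum Hall effect in graphene}, Phys. Rev. B
75, 165411 (2007).
\bibitem{Le} A. Lesniewski, {\it Effective action for the Yukawa$_2$ quantum field theory},
Commun. Math. Phys. 108, 437 (1987).
\bibitem{M} V. Mastropietro, {\it Weyl semimetallic phase in an interacting lattice system},
J. Stat. Phys. 157, 830 (2014).
\bibitem{Ne} G. Nenciu, {\it On asymptotic perturbation theory for quantum mechanics: almost
invariant subspaces and gauge invariant magnetic perturbation theory}, J. Math. Phys. 43, 1273
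(2002).
\bibitem{NTW} Q. Niu, D.~J. Thouless, Y.-S. Wu, Phys. Rev. B 31, 3372 (1985).
\bibitem{No} K.~S. Novoselov et al., Nature 438, 197 (2005).
\bibitem{PS} W. de Siqueira Pedra, M. Salmhofer, {\it Determinant bounds and the Matsubara UV
problem of many-fermion systems}, Commun. Math. Phys. 282, 797 (2008).
\bibitem{SW} M. Salmhofer, C. Wieczerkowski, {\it Positivity and convergence in fermionic quantum
field theory}, J. Stat. Phys. 99, 557 (2000).
\bibitem{Zh} Y. Zhang, Y.-W. Tan, H.~L. Stormer, P. Kim, Nature 438, 201 (2005).
\end{thebibliography}

\end{document}
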